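\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Yes}{\mathsf{Yes}}
\newcommand{\No}{\mathsf{No}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\Lin}{\mathrm{Lin}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Ent}{\mathrm{Ent}}
\DeclareMathOperator{\cost}{cost}

\title{The Cost of Verifying General Distribution Properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
With the help of an untrusted prover, label-invariant properties of a distribution over $[N]$ can be verified with $\tO(\sqrt N)$ samples and communication. For general properties decided by small-depth circuits, the best statistically sound protocol, due to Herman and Rothblum, has exponent above $0.9$. We determine the exponent for the class of properties that uniform $\NC$ circuits can decide from a table of approximate probabilities. Under the randomized Exponential Time Hypothesis, it is $3/4$.
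\begin{itemize}
\item Unconditionally, for every $c\in[N^{3/4},N]$, every such property has a statistically sound interactive proof with $\tO(N^{3/2}/c)$ samples and with $\tO(c)$ communication and verifier time.
\item Under the hypothesis, the exponents are optimal along this whole tradeoff for polynomial-time verifiers, with private coins and any number of rounds.
\item Cost $\tO(N^{4/5})$ can be attained with public coins, and hence with differential privacy. Cost $\tO(N^{7/8})$ can be attained with a polynomial-time honest prover.
\end{itemize}
The upper bound starts from an idea of Du, Dwork, Tankala, and Zhang: a public hash function can steer the prover to a message that the verifier might have computed from its own sample. We steer the prover to a sample far larger than any the verifier could draw or read, and we delegate a computation on that sample.
\end{abstract}

\newpage
\tableofcontents
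\newpage

\section{Introduction}
How much of a distribution must we see, and how much must we be told, before we can trust a claim about it? In the model of Chiesa and Gur~\cite{CG18}, a verifier draws samples from a distribution $D$ over $[N]$ and talks to a prover who knows $D$ but may lie. Chiesa and Gur observed that $O(\sqrt N)$ samples suffice for every property if the prover sends all of $D$, and that $\Omega(\sqrt N)$ samples are needed even for uniformity. Sending $D$ takes linear communication, so the challenge is to make both resources sublinear at once.

Herman and Rothblum achieved $\tO(\sqrt N)$ samples and communication for \emph{label-invariant} properties, such as entropy and support size~\cite{HR22,HR23}. Most analyses of data do depend on the labels. For general properties that small-depth circuits can decide from a description of $D$, they gave a protocol of cost $\tO(N^{1-\alpha})$ for a constant $\alpha<0.1$~\cite{HR24}. They later reached $\tO(\sqrt N)$ using cryptography, with soundness against efficient provers only~\cite{HR25}. To our knowledge, the gap between $\sqrt N$ and $N^{1-\alpha}$ for statistical soundness has not narrowed since.

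\emph{What does it cost to verify a general property of a distribution against an unbounded prover?}

We answer this question for the properties that a uniform $\NC$ circuit can decide when it is given each probability to a few significant digits (Definition~\ref{def:decidable}). In Section~\ref{sec:upper} we give a protocol with $\tO(c)$ communication and $\tO(N^{3/2}/c)$ samples, for every $c$ between $N^{3/4}$ and $N$. In Section~\ref{sec:lower} we show that the product $N^{3/2}$ is necessary for one property in the class, unless satisfiability has subexponential randomized algorithms. So general properties are polynomially harder to verify than label-invariant ones, under that hypothesis.

Our starting point comes from work on privacy. Du, Dwork, Tankala, and Zhang~\cite{DDTZ26} showed that a sufficiently private verifier can replace its message by public coins. The coins assign a pairwise independent value $U_m\in(0,1]$ to each possible message $m$. The prover finds a message for which $U_m$ is not much larger than the probability of $m$, and the verifier makes the same comparison with a stand-in for that probability. We apply this steering to a different object: the counts in a sample of size $\tO(N)$. Such a sample is enough to decide the property, and the hash leaves the prover very little freedom in choosing it. The sample is never sent. Most of our work goes into checking the steering condition, and the decision of the circuit, while reading only a small part of it.

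The same framework gives a public-coin protocol of cost $\tO(N^{4/5})$, which can be made differentially private (Section~\ref{sec:public}). The honest prover in these protocols searches through $2^{\tO(N/c)}$ candidates. Section~\ref{sec:efficient} gives a variant of cost $\tO(N^{7/8})$ whose honest prover runs in polynomial time.

We point out the limits of these results. The protocol of~\cite{HR24} assumes that the circuit can approximate the \emph{distance} to the property. For $\NC$ circuits this is a special case of our definition, so all of our upper bounds apply to it. Our hard property is not of this kind, and for that subclass we only place the exponent between $1/2$ and $3/4$. Also, \cite{HR24} treats deeper circuits and bounded space, and its honest prover needs only a quasi-linear number of samples. We treat $\NC$, and our honest prover knows $D$.

\subsection{Additional Related Work}
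The steering in~\cite{DDTZ26} combines correlated sampling~\cite{KT02,Hol07}, its use for replicability~\cite{ILPS22,BGH23}, and hashing in the style of Goldwasser and Sipser~\cite{GS86}. Public-coin and differentially private protocols for label-invariant properties, with cost $\tO(N^{2/3})$ at constant privacy parameters, appear in~\cite{Her24} and~\cite{DDTZ26}. Other recent work lowers the sample complexity by changing the task~\cite{CPSTY25} or the oracle~\cite{BBCS26}.

Interactive proofs of proximity for strings in $\NC$ languages were constructed by Rothblum, Vadhan, and Wigderson~\cite{RVW13} from the protocol of~\cite{GKR15}. Rothblum and Rothblum~\cite{RR20} reduced the overhead by repeatedly folding one half of the string onto a randomly permuted copy of the other; see~\cite{BGHK25} for an extension to another distance. Lemma~\ref{lem:open} follows this plan, with likelihood in place of distance. The outline of representing $D$ by a string, running a proof of proximity, and then checking claimed probabilities is due to~\cite{HR24}. Checking claimed probabilities through collisions goes back to~\cite{HR22,HR23}, and splitting heavy elements is from~\cite{DK16}.

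Our lower bound borrows an idea of Kalai and Rothblum~\cite{KR15}, who obtained conditional lower bounds for proofs of proximity with query access by hiding a witness in a hash of the input. The step that yields the exponent $3/2$ is specific to sample access.

\section{Preliminaries}
A \emph{distribution problem} is a pair $(\Yes,\No)$ of disjoint sets of distributions over $[N]$, one pair for each $N$. Typically $\Yes$ is a property, or a neighborhood of one, and $\No$ consists of the distributions far from it in total variation distance. In an \emph{interactive proof}, the verifier has independent samples from $D$, the prover knows $D$, and:
\begin{itemize}
\item \textbf{Completeness:} If $D\in\Yes$, the honest prover makes the verifier accept with probability at least $2/3$.
\item \textbf{Soundness:} If $D\in\No$, no prover makes the verifier accept with probability above $1/3$.
\end{itemize}
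Communication counts the bits sent in both directions. A protocol is \emph{public-coin} if the verifier's messages are fresh random strings, independent of its samples. It is \emph{$\eps$-differentially private} ($\eps$-DP)~\cite{DMNS06} if, for every prover, replacing one sample changes the probability of any event about the transcript and the decision by a factor of at most $e^\eps$.

Throughout, $\NC$ means logspace-uniform Boolean circuits of polynomial size and polylogarithmic depth. A \emph{table} is a vector $p\in[0,1]^N$ whose entries are multiples of $N^{-2}$.

\begin{definition}\label{def:decidable}
The problem $(\Yes,\No)$ is \emph{$\sigma$-decidable in $\NC$} if there is an $\NC$ circuit $C$ on tables such that
\begin{enumerate}[label=(\roman*)]
\item $C(p)=1$ whenever some $D\in\Yes$ has $|p(j)-D(j)|\le\sigma\,(D(j)+1/N)$ for all $j\in[N]$;
\item $C(p)=0$ whenever some $D\in\No$ has $\|p-D\|_1\le\sigma$.
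\end{enumerate}
\end{definition}

The condition in (i) implies $\|p-D\|_1\le2\sigma$. So if the distance to a property can be approximated to within $\sigma$ in $\NC$, then distinguishing distance at most $\xi$ from distance at least $\xi+10\sigma$ is $\sigma$-decidable: normalize $p$ and estimate its distance. For a second example, fix any language in $\NC$, and consider the property of being uniform on a set whose indicator vector is in the language. Distinguishing this property from distance $2\sigma$ is $\sigma$-decidable for $\sigma<1/4$. The circuit recovers the set by thresholding at $1/(2N)$, tests membership, and checks that $p$ is within $2\sigma$ in $\ell_1$ of the uniform distribution on the set.

\begin{lemma}[\cite{GKR15}, in the form used in \cite{RVW13}]\label{lem:gkr}
Let $\Phi$ be an $\NC$ predicate on strings of length $N^{\Theta(1)}$. There is a public-coin protocol whose verifier runs in time $\operatorname{polylog}N$ without reading the input, and either rejects or specifies $\operatorname{polylog}N$ linear equations over $\F_2$ in the input bits. Each coefficient can be computed from the transcript in time $\operatorname{polylog}N$. If $\Phi(X)=1$, a polynomial-time prover holding $X$ always leads the verifier to equations that $X$ satisfies. For each fixed $X$ with $\Phi(X)=0$, no prover does so with probability above $1/2$, and $r$ parallel repetitions reduce this bound to $2^{-r}$.
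\end{lemma}

The equations state the value of a low-degree extension of $X$ at one point. A verifier who holds $X$ can check them in quasi-linear time.

\begin{definition}\label{def:eth}
The \emph{randomized Exponential Time Hypothesis} (rETH) states that for some $\delta>0$, no bounded-error randomized algorithm decides 3-SAT on $\ell$ variables in time $O(2^{\delta\ell})$. By the sparsification lemma~\cite{IPZ01}, it implies that there is a constant $\Delta$ for which formulas with at most $\Delta\ell$ clauses cannot be decided in randomized time $2^{o(\ell)}$.
\end{definition}

\paragraph{Miscellaneous Notation}
We assume that $N$ is large, that $N^{-o(1)}\le\sigma\le1$, and that $\sigma$ and $c$ are logspace-computable functions of $N$. The notation $\tO$ hides polynomials in $\log N$ and $1/\sigma$. ``With high probability'' means with probability $1-o(1)$, uniformly over $D$ and the prover. Logarithms and exponentials are evaluated to $O(\log N)$ bits, which all of our tests tolerate. For a distribution $P$ and a function $\varphi$, we write $P\varphi=\sum_xP(x)\varphi(x)$.

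\section{Technical Overview}

\subsection{Upper Bound for General Properties}
\begin{theorem}[Informal]
Every problem that is $\sigma$-decidable in $\NC$ can be verified with $\tO(c)$ communication and $\tO(N^{3/2}/c)$ samples, for any $c\in[N^{3/4},N]$.
\end{theorem}

Put $\eta=c/N$. We would like to represent $D$ by a string and delegate the evaluation of $C$ on it. With $\tO(c)$ communication, Lemma~\ref{lem:gkr} allows a union bound over about $2^c$ strings. So there should be at most that many strings that the verifier cannot tell from a correct one.

With $\sqrt N/\eta$ samples, the verifier cannot notice relative perturbations of size about $\sqrt\eta$ in all the probabilities. If the string lists rounded probabilities, these perturbations can change about $\sqrt\eta N$ entries, which is much more than $c$. A random sample of size $\tO(N)$ is less sensitive: the same perturbation moves its law by only $\tO(\eta N)=\tO(c)$ in relative entropy. A sample also has a great deal of entropy of its own, and the steering of~\cite{DDTZ26} removes it. We cut the domain into blocks of size $\tO(1/\eta)$. In each block the prover must choose a vector of counts $z$ with $U(z)\le N^2W(z)$, where $U$ is the hash and $W$ is the Poisson likelihood of $z$. Only polynomially many vectors qualify.

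A dishonest prover may miss this condition slightly in many blocks, or badly in a few. We account for both by charging $\ln(U(z)/W(z))$ to each block. We design a proof of proximity which, on a $\No$ instance, forces the prover to open a random $\eta$ fraction of the blocks at a total charge well above the honest one.

It remains to measure the charge without knowing $D$. The prover tags the opened elements with claimed probabilities. The resulting error in the log-likelihood is at most a linear statistic, which is easy to estimate, plus a multiple of a relative entropy. The verifier has too few collisions among the opened elements to estimate the latter directly. However, its only nonlinear part is the contribution of those elements to the entropy of the distribution, and this is close to an $\eta$ fraction of the whole entropy. A lower bound on the whole entropy can be verified to precision $\eta$ with $\tO(\sqrt N/\eta)$ samples.

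\subsection{Lower Bound for General Properties}
\begin{theorem}[Informal]
Under rETH, there is a problem in the class for which a polynomial-time verifier with $N^\alpha$ samples needs $\Omega(N^{3/2-\alpha})$ communication, for every $\alpha\in(1/2,1]$.
\end{theorem}

The distribution describes a formula on $\ell$ variables and a long bit string, and each sample shows a noisy copy of one bit. The property asks that the parities of $\ell$ segments of the string satisfy the formula. A prover who knows a satisfying assignment can reach the property from a random string by flipping at most one bit per segment. If we generate samples from the unflipped string with slightly \emph{less} noise, the flips supply exactly the missing noise. The difference shows only in the joint law of several samples, and detecting it takes about $N^{3/2}/\ell$ of them. With fewer samples, a protocol for the property is a protocol for satisfiability, and under rETH it must communicate $\Omega(\ell)$ bits.

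\subsection{Public-Coin and Differentially Private Protocols}
\begin{theorem}[Informal]
Every problem in the class has an $\eps$-DP public-coin protocol with $\tO(N^{4/5})$ communication and $\tO(N^{4/5}/\eps)$ samples.
\end{theorem}

The verifier reveals samples only when it verifies the entropy. We replace that step by a direct $\chi^2$ test on the opened elements, which needs no messages but more samples.

\subsection{A Polynomial-Time Prover}
\begin{theorem}[Informal]
Every problem in the class has a protocol with $\tO(N^{7/8})$ samples and communication whose honest prover runs in polynomial time.
\end{theorem}

Here we give up steering and round the probabilities on a randomly shifted grid. The other components are unchanged.

\section{Upper Bound for General Properties}\label{sec:upper}

\begin{theorem}\label{thm:upper}
Let $(\Yes,\No)$ be $\sigma$-decidable in $\NC$, and let $N^{3/4}\le c\le N$. There is an interactive proof with the following guarantees.
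\begin{description}
\item[Completeness.] If $D\in\Yes$ and the prover is honest, the verifier accepts with high probability.
\item[Soundness.] If $D\in\No$, then for every prover the verifier rejects with high probability.
\end{description}
It uses $\tO(N^{3/2}/c)$ samples and $\operatorname{polylog}N$ rounds. The communication and the verifier's running time are $\tO(c)$.
\end{theorem}

\subsection{Parameters and the splitting map}\label{sec:params}
Let $\rho=\sigma/20$. Choose powers of two $n,b$ and a field $\F$ of characteristic two with
\[
2N\le n<4N,\qquad \frac Nc\ln^4N\le b<\frac{2N}c\ln^4N,\qquad N^2\le|\F|<2N^2 .
\]
We identify $\F$ with $\{0,\dots,|\F|-1\}$ through binary expansions. Put
\[
m=\frac nb,\qquad\theta=\frac1b,\qquad\Sigma=\F^b,\qquad\kappa=\frac12\ln|\Sigma|,\qquad t=m\lceil\ln^2N\rceil,
\]
and let $g$ be the least power of two with $g\kappa\ge t\ln^2N$. There will be $m$ blocks of size $b$, and a $\theta$ fraction of them will be opened. Since $b\le N^{1/4+o(1)}$,
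\begin{equation}\label{eq:params}
b\ln N\le\kappa\le2b\ln N,\qquad t+b^3=\tO(c),\qquad b^2\ln N=o(t),\qquad\kappa=o(\theta t).
\end{equation}
Also $g\le m$, and $\theta g$ is a positive integer. Next put $k=n\lceil\rho^{-2}\ln^2N\rceil$ and $\gamma=m/k$. These are the expected size of the prover's sample and the precision of the verifier's estimates. Finally, let
\begin{equation}\label{eq:s}
s=\Bigl\lceil\Bigl(\frac{\sqrt n}{\gamma}+\frac1{\theta\gamma^2}\Bigr)\ln^4N\Bigr\rceil,\qquad M=s+\lceil t/\rho\rceil .
\end{equation}
Both $1/\theta$ and $1/\gamma$ are $\tO(N/c)$, and $(N/c)^2\le\sqrt N$. Hence $s=\tO(N^{3/2}/c)$ and $M=\tO(c)$.

If $M>N$, then $N=\tO(c)$ and we use the protocol of~\cite{CG18}. The prover sends a table $p$ that sums to one and is within $N^{-2}$ of $D$ in each entry. The verifier tests identity to $p$ at $\ell_1$ distance $\sigma$ with $\tO(\sqrt N)$ samples~\cite{VV17}, too few to notice the rounding, and checks $C(p)=1$ by Lemma~\ref{lem:gkr}. From now on we assume $M\le N$.

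A \emph{splitting} is a list of positive integers $(a_j)_{j\in[N]}$ with $\sum_j(a_j-1)\le M$. It can be described in $\tO(M)$ bits. Assign to each $j$ in turn the next $a_j$ points of $[n]$, its \emph{copies}. Define a distribution $P$ on $[n]$ by
\[
P(x)=\frac1{2n}+\frac{D(j)}{2a_j}\ \text{ if $x$ is a copy of $j$},\qquad P(x)=\frac1{2n}\ \text{ otherwise}.
\]
One sample from $D$ yields one sample from $P$. The \emph{honest} splitting is $a_j=1+\lfloor MD(j)\rfloor$, for which $\max_xP(x)\le1/M$.

A \emph{tag} is a multiple of $n^{-5}$ in $[1/(2n),1]$. The \emph{true tag} $q^*_x$ is $P(x)$ rounded up to a tag.

For $v\in\mathbb R_{\ge0}^n$, let $p_v$ be the table whose $j$th entry is the sum of $2v_x-1/n$ over the copies $x$ of $j$, clipped to $[0,1]$ and rounded. Define $\Psi(v)=1$ if
\[
\max_xv_x\le2/M,\qquad\sum_xv_x\ge1-\rho,\qquad\text{and}\qquad C(p_v)=1,
\]
and $\Psi(v)=0$ otherwise.

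\begin{lemma}[Splitting-map guarantees]\label{lem:split}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $D\in\Yes$, the splitting is honest, and $|v_x-q_x^*|\le\rho q_x^*$ for all $x$, then $\Psi(v)=1$.
\item If $D\in\No$, the splitting is arbitrary, and $\sum_{x\in S}|v_x-P(x)|\le\rho$ for a set $S$ that omits at most $t/\ln N$ points of $[n]$, then $\Psi(v)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i), $\sum_xv_x\ge1-\rho$ and $|v_x-P(x)|\le2\rho P(x)$, so $v_x\le2/M$. Since $a_j/n\le D(j)+1/N$,
\[
|p_v(j)-D(j)|\le2\rho\,(D(j)+a_j/n)+N^{-2}\le\sigma\,(D(j)+1/N).
\]
Thus $C(p_v)=1$.

In (ii), suppose that $v$ meets the first two conditions. Its mass outside $S$ is at most $2t/(M\ln N)\le\rho$. So its mass in $S$ is at least $1-2\rho$, and $P(S)\ge1-3\rho$. It follows that $\|v-P\|_1\le5\rho$ and $\|p_v-D\|_1\le10\rho+1/N\le\sigma$. Thus $C(p_v)=0$.
\end{proof}

\subsection{The protocol}\label{sec:protocol}
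The protocol calls two subprotocols, which we describe in the next two subsections. Any rejection is announced at the end.

\begin{enumerate}[leftmargin=*,label=\textbf{Step \arabic*.}]
\item The prover sends a splitting. The honest prover sends the honest one.

\item The verifier sends a uniformly random invertible affine map $\pi$ of the field with $n$ elements, viewed as a permutation of $[n]$. Order $[n]$ by $\pi$ and cut it into $m$ blocks of size $b$. A string $Z\in\Sigma^m$ now assigns a count $Z_x$ to each $x\in[n]$.

The verifier also sends a pairwise independent hash function $U$ from $\Sigma$ to $\{1/|\Sigma|,2/|\Sigma|,\dots,1\}$ with uniform values. It is given by a random Toeplitz matrix over $\F$ and a random offset.

\item For a positive vector $q$, the Poisson likelihood of $z\in\Sigma$ in block $i$ is
\[
W_{q,i}(z)=\prod_{x\in\text{block }i}e^{-kq_x}\frac{(kq_x)^{z_x}}{z_x!}.
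\]
Call $z$ \emph{typical} for block $i$ if $|z_x-kq_x^*|\le\rho kq_x^*$ throughout the block. For each block, the honest prover picks a typical $z$ with $U(z)\le N^2W_{q^*,i}(z)$. These choices form a string $Z\in\Sigma^m$, which is not sent.

\item The parties run the opening protocol of Lemma~\ref{lem:open} for the predicate $\Phi(w,Z)=\Psi(Z/k)$, where $w$ consists of the splitting and $\pi$. The verifier obtains symbols $z^{(i)}$ for a set $I$ of $\theta m$ blocks. Let $Q\subseteq[n]$ be the union of these blocks, and let $(z_x)_{x\in Q}$ be the opened counts.

\item The prover sends tags $(q_x)_{x\in Q}$; the honest prover sends the true tags. The verifier checks that $z_x\le2kq_x$ on $Q$. For each $i\in I$ it computes $\ln(U(z^{(i)})/W_{q,i}(z^{(i)}))$ to within $1$ and checks that the result is at most $2\ln N+1$. This check passes if $U\le N^2W_{q,i}$ at $z^{(i)}$, and fails if $U>N^3W_{q,i}$ there.

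\item The parties run the tag test of Lemma~\ref{lem:tags} with $f(x)=1-z_x/(kq_x)$. The verifier accepts if nothing has failed.
\end{enumerate}

\subsection{Opening a string of low likelihood}
A \emph{weighting} of length $\ell$ is a tuple $\mu=(\mu_1,\dots,\mu_\ell)$ of nonnegative functions on $\Sigma$, each with sum at most one. For $z\in\Sigma$ and $Z=(Z_1,\dots,Z_\ell)\in\Sigma^\ell$, define
\[
\cost_i(z)=\min\Bigl\{\kappa,\ \ln\frac1{\mu_i(z)}\Bigr\},\qquad\cost(Z)=\sum_{i=1}^\ell\cost_i(Z_i).
\]
In this subsection, subscripts on strings index symbols of $\Sigma$. We have $\sum_ze^{-2\cost_i(z)}\le1+|\Sigma|e^{-2\kappa}=2$ for every $i$. Multiplying over $i$ shows that, for $\ell\le m$,
\begin{equation}\label{eq:count}
\bigl|\{Z\in\Sigma^\ell:\cost(Z)\le t\}\bigr|\le2^\ell e^{2t}\le e^{3t}.
\end{equation}

\begin{lemma}[Opening protocol]\label{lem:open}
Let $\Phi(w,Z)$ be an $\NC$ predicate, where $w$ has length $\tO(c)$ and is known to both parties, and $Z\in\Sigma^m$. There is a public-coin protocol with $\operatorname{polylog}N$ rounds and with communication and verifier time $\tO(c)$, as follows. The verifier's coins alone determine a set $I\subseteq[m]$ of size $\theta m$, and the verifier either rejects or outputs symbols $(z^{(i)})_{i\in I}$.
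\begin{description}
\item[Completeness.] A polynomial-time prover who holds $Z$ with $\Phi(w,Z)=1$ makes the verifier output $(Z_i)_{i\in I}$ with high probability.
\item[Soundness.] Fix a weighting $\mu$ of length $m$ such that $\Phi(w,Z)=0$ whenever $\cost(Z)\le t$. For every prover, with high probability the verifier rejects or
\[
\sum_{i\in I}\ln\frac1{\mu_i(z^{(i)})}\ge\frac{\theta t}4 .
\]
\end{description}
\end{lemma}

The protocol does not depend on $\mu$. This matters because our weighting will depend on the unknown distribution.

\begin{proof}
A \emph{claim} is a system $AZ=y$ of $h$ linear equations over $\F$. Here $h=\tO(t)$ is at least $15t$ and at least the number of equations produced in Phase~1. A \emph{fingerprint} is a linear map $X\mapsto(\sum_jx_j\xi_l^{\,j})_{l\le h}$, where $x_j\in\F$ are the coordinates of $X$ and $\xi_1,\dots,\xi_h\in\F$ are independent and uniform. All our vectors have length at most $N^{1+o(1)}\le|\F|/e$. So a fingerprint sends a fixed nonzero vector to zero with probability at most $e^{-h}$.

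We describe the honest prover's messages. Conditions marked as \emph{required} are all checked in Phase~4.

\paragraph{Phase 1.}
Run $6t$ parallel copies of Lemma~\ref{lem:gkr} for $\Phi$, and substitute the known $w$ into the equations. Each equation then has the form $\operatorname{Tr}\langle a,Z\rangle=\beta$ with $a\in\F^n$, where $\operatorname{Tr}$ is the trace from $\F$ to $\F_2$. The prover sends $\langle a,Z\rangle$, which is required to have trace $\beta$. These values, padded with trivial equations, form the first claim.

\paragraph{Phase 2.}
While the current string has length $\ell>g$, write it as $(X,Y)$ with $X,Y\in\Sigma^{\ell/2}$. Write the current claim as $A_0X+A_1Y=y$, and fold as follows.
\begin{enumerate}[label=(\alph*)]
\item The verifier sends a fingerprint $H$. The prover sends $A_0X$, $HX$, $A_1Y$, $HY$. The first and third are required to sum to $y$.
\item The verifier sends a uniform shift $a$ modulo $\ell/2$ and a uniform invertible matrix $G\in\F^{b\times b}$. They define an invertible linear map $R$ by $(RY)_i=GY_{i+a}$. Let $B$ be the matrix obtained by stacking $A_0$, $H$, $A_1R^{-1}$, $HR^{-1}$. The prover sends $v_0=BX$ and $v_1=BRY$. The first two parts of $v_0$ and the last two parts of $v_1$ are required to repeat the message in~(a).
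\item The verifier sends a uniform nonzero $r\in\F$ and a new fingerprint $H'$. The new string is $Z'=X+rRY$, and the new claim is $H'BZ'=H'(v_0+rv_1)$.
\end{enumerate}

\paragraph{Phase 3.}
The prover sends the final string $u\in\Sigma^g$, which is required to satisfy the final claim. Each $u_j$ is a known linear function of a \emph{group} of $m/g$ original symbols. The groups partition $[m]$ and depend only on the shifts. The verifier chooses $\theta g$ of the groups uniformly at random, and $I$ is their union. The prover sends $z^{(i)}=Z_i$ for $i\in I$. In each chosen group $j$, these symbols are required to fold to $u_j$.

\paragraph{Phase 4.}
The conjunction of all requirements is an $\NC$ predicate of $w$ and the transcript, since it involves $O(\log N)$ stages of matrix products and inversions of polynomial size. The verifier holds this input, of length $\tO(c)$, and checks the predicate with $\lceil\ln N\rceil$ copies of Lemma~\ref{lem:gkr}.

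\paragraph{Completeness and complexity.}
The honest messages satisfy every requirement. Each fold communicates $O(h+b^2)$ field elements, and drawing $G$ takes time $\tO(b^3)$. Phase~3 communicates $gb+\theta mb=\tO(c)$ field elements. The verifier never writes down the matrices of the claims. The bounds follow from~\eqref{eq:params}. All random choices can be derived from $\tO(c)$ fair coins with statistical error $o(1)$.

\paragraph{Soundness.}
If a requirement is violated, Phase~4 rejects with high probability. So we may restrict attention to transcripts in which all requirements hold. Call a claim \emph{$\tau$-costly} if each of its solutions has cost greater than $\tau$. By~\eqref{eq:count} and a union bound, Phase~1 rejects or produces a $t$-costly claim, except with probability $e^{3t}2^{-6t}=o(1)$.

We fold the weighting along with the string. If $\mu^X,\mu^Y$ are the halves of the current weighting and $R$ is given by $(a,G)$, define
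\[
\mu^R_i(z)=\sum_{x+Gy=z}\mu^X_i(x)\,\mu^Y_{i+a}(y).
\]
This is a weighting of length $\ell/2$, and we write $\cost^R$ for its cost. The weighting after the fold is $\mu^{rR}$. For $0<\tau\le t$, put
\[
\tau'=\tau-\frac\ell2-\frac{t^2\ln^2N}{4\kappa\ell}.
\]

\begin{claim}\label{cl:fixed}
For a fixed string $(X,Y)$ of cost greater than $\tau$, we have $\Pr_R[\cost^R(X+RY)\le\tau']=O(1/\ln^2N)$.
\end{claim}

To prove the claim, choose $0\le\alpha_i\le\cost_i(X_i)$ and $0\le\beta_i\le\cost_{\ell/2+i}(Y_i)$ with $\sum_i(\alpha_i+\beta_i)=\tau$. Consider the sum that defines $\mu^R_i(X_i+GY_{i+a})$. The only term with $y=Y_{i+a}$ has $x=X_i$, and it is at most $e^{-\alpha_i-\beta_{i+a}}$. A pair with $y\ne Y_{i+a}$ appears only if $G(y-Y_{i+a})=X_i-x$, which has probability at most $1/(|\Sigma|-1)\le2e^{-2\kappa}$ over $G$. By Markov's inequality and a union bound, these pairs contribute at most $e^{-\kappa}$ for every $i$, except with probability $me^{-\kappa}\le1/N$. In that case
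\[
\cost^R_i(X_i+GY_{i+a})\ge\min\{\alpha_i+\beta_{i+a},\kappa\}-\ln2\ge\alpha_i+\beta_{i+a}-\frac{\alpha_i\beta_{i+a}}\kappa-\ln2,
\]
where the last step uses $(\kappa-\alpha_i)(\kappa-\beta_{i+a})\ge0$. Over the random shift,
\[
\E_a\sum_i\frac{\alpha_i\beta_{i+a}}\kappa=\frac{(\sum_i\alpha_i)(\sum_i\beta_i)}{\kappa\ell/2}\le\frac{t^2}{2\kappa\ell}.
\]
So this sum exceeds $t^2\ln^2N/(4\kappa\ell)$ with probability at most $2/\ln^2N$. This proves Claim~\ref{cl:fixed}.

\begin{claim}\label{cl:fold}
If the current claim is $\tau$-costly, then the new claim is $\tau'$-costly for $\mu^{rR}$, except with probability $O(1/\ln^2N)$.
\end{claim}

Let $\mathcal C_R=\{Z'\in\Sigma^{\ell/2}:\cost^R(Z')\le\tau'\}$. Let $\mathcal E$ be the set of pairs $(X,Y)$ for which there are a map $R$ and distinct nonzero $r,r'$ with
\[
X+rRY\in\mathcal C_{rR}\qquad\text{and}\qquad X+r'RY\in\mathcal C_{r'R}.
\]
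The pair is determined by $R,r,r'$ and these two strings. Hence $|\mathcal E|\le m|\F|^{b^2+2}e^{6t}\le e^{7t}$, by~\eqref{eq:params} and~\eqref{eq:count}. The set $\mathcal E$ is fixed before $H$ is drawn. So $(X,Y)\mapsto(HX,HY)$ is injective on $\mathcal E$, except with probability $e^{14t-h}\le e^{-t}$. Assume it is injective. Then at most one pair $(X^*,Y^*)\in\mathcal E$ agrees with the prover's message in~(a). If this pair exists, it is determined before $R$ is drawn, and it satisfies the current claim, so its cost exceeds $\tau$.

After step~(b), call a nonzero $r$ \emph{bad} if some $Z'\in\mathcal C_{rR}$ has $BZ'=v_0+rv_1$. Suppose that $r\ne r'$ are both bad, with witnesses $Z',Z''$. Solve $X+rRY=Z'$ and $X+r'RY=Z''$. Then $(X,Y)\in\mathcal E$, and linearity gives $BX=v_0$ and $BRY=v_1$. So $(X,Y)$ agrees with the message in~(a) and equals $(X^*,Y^*)$.

Thus either there is at most one bad value, or every bad $r$ satisfies $X^*+rRY^*\in\mathcal C_{rR}$. Since $rR$ has the same distribution as $R$, Claim~\ref{cl:fixed} shows that the verifier's $r$ is bad with probability at most $1/(|\F|-1)+O(1/\ln^2N)$. If $r$ is not bad, then $BZ'-v_0-rv_1\ne0$ for every $Z'\in\mathcal C_{rR}$. The fingerprint $H'$ keeps all these vectors nonzero, except with probability $e^{3t-h}$. This proves Claim~\ref{cl:fold}.

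There are $O(\log N)$ folds, with $\ell=m,m/2,\dots,2g$. The total decrease in $\tau$ is at most
\[
m+\frac{t^2\ln^2N}{4\kappa g}\le\frac t2.
\]
So with high probability the final claim is $(t/2)$-costly, and $\cost(u)>t/2$ for the final weighting. The string $u$ is fixed before the groups are chosen, and each of its symbols has cost in $[0,\kappa]$. The total cost of the chosen symbols therefore has mean at least $\theta t/2$ and variance at most $\kappa$ times its mean. By Chebyshev's inequality it is at least $\theta t/4$, except with probability $8\kappa/(\theta t)=o(1)$.

Finally, if the symbols $z^{(i)}$ in group $j$ fold to $u_j$, then $\prod_i\mu_i(z^{(i)})$ is one of the terms in the final weight of $u_j$. So the sum of $\ln(1/\mu_i(z^{(i)}))$ over the group is at least the cost of $u_j$. Summing over the chosen groups completes the proof.
\end{proof}

\subsection{A test for tags}
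Call a random set $Q\subseteq[n]$ of size $\theta n$ \emph{balanced} if all pairs of distinct points lie in $Q$ with the same probability. Its first two moments are then those of a uniform subset of that size. So for every fixed function $\varphi$,
\begin{equation}\label{eq:balanced}
\E\sum_{x\in Q}\varphi(x)=\theta\sum_{x\in[n]}\varphi(x),\qquad\operatorname{Var}\sum_{x\in Q}\varphi(x)\le\theta\sum_{x\in[n]}\varphi(x)^2 .
\end{equation}
Given tags $(q_x)_{x\in Q}$ and a function $f:Q\to[-1,1]$, define
\[
\Lin=\sum_{x\in Q}f(x)\bigl(P(x)-q_x\bigr),\qquad
\Div=\sum_{x\in Q}\Bigl(P(x)\ln\frac{P(x)}{q_x}-P(x)+q_x\Bigr).
\]
Every term of $\Div$ is nonnegative.

\begin{lemma}[Tag test]\label{lem:tags}
Let $\gamma\in[1/n,1]$, and define $s$ by~\eqref{eq:s}. Let $P$ be a fixed distribution on $[n]$ with $\min_xP(x)\ge1/(2n)$, and let $Q$ be balanced. The tags and $f$ are known to the verifier and may depend arbitrarily on $P$ and $Q$. There is a two-message test with $\tO(s)$ fresh samples, $\tO(s)$ communication, and $\tO(s+|Q|)$ verifier time such that:
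\begin{enumerate}[label=(\roman*)]
\item if $\max_xP(x)\le1/s$, the tags are true, and the prover is honest, then it accepts with high probability;
\item for every prover, the probability that it accepts while $\max\{\Lin,\Div\}>\theta\gamma$ is $o(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The verifier first draws $s\lceil\ln^2N\rceil$ samples from $P$ and rejects if some point occurs more than $2\ln^2N$ times. By Chernoff bounds, with high probability this passes when $\max P\le1/s$ and fails when $\max P>4/s$. We may therefore assume $\max P\le4/s$.

The verifier then sends fresh samples $x_1,\dots,x_s$ and receives tags $r_1,\dots,r_s$ for them. The honest prover sends the true tags. Put
\[
\widehat\Ent=\frac1s\sum_j\ln\frac1{r_j},\qquad\varphi(x)=\frac1s\sum_{j:\,x_j=x}\frac1{r_j}.
\]
Let $\widehat P$ be the empirical distribution of $s$ further samples, and put
\[
\widehat\Lin=\sum_{x\in Q}f(x)\bigl(\widehat P(x)-q_x\bigr),\qquad
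\widehat\Div=-\theta\,\widehat\Ent+\sum_{x\in Q}\Bigl(\widehat P(x)\Bigl(\ln\frac1{q_x}-1\Bigr)+q_x\Bigr).
\]
The verifier accepts if $\widehat P\varphi\le1+\gamma/8$ and both $\widehat\Lin$ and $\widehat\Div$ are at most $\theta\gamma/2$.

Let $\Ent=\sum_xP(x)\ln(1/P(x))$. The following hold with high probability. In each case where we give a variance bound, the statement follows from Chebyshev's inequality.
\begin{enumerate}[label=(\alph*)]
\item $P(Q)\le\theta\ln N$, by Markov's inequality. Also $\sum_{x\in Q}P(x)\ln P(x)=-\theta\,\Ent+o(\theta\gamma)$, since by~\eqref{eq:balanced} the variance is at most $4\theta\ln^2(2n)/s=o(\theta^2\gamma^2)$.
\item $\frac1s\sum_j\ln(1/P(x_j))=\Ent+o(\gamma)$, since the variance is at most $\ln^2(2n)/s$. Also no point occurs more than $\ln N$ times among the $x_j$, since the failure probability is at most $n(4e/\ln N)^{\ln N}$.
\item Replacing $\widehat P$ by $P$ changes $\widehat\Lin$ and $\widehat\Div$ by $o(\theta\gamma)$. Given (a), the variances are $O(\theta\ln^3N/s)=o(\theta^2\gamma^2)$.
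\item $|\widehat P\varphi-P\varphi|\le o(\gamma)\sqrt{P\varphi}$. Given (b), we have $\varphi\le2n\ln N/s$, so the variance is at most $(2n\ln N/s^2)\,P\varphi=o(\gamma^2)\,P\varphi$.
\end{enumerate}
From (a) and (c),
\begin{equation}\label{eq:estimates}
\widehat\Lin=\Lin+o(\theta\gamma),\qquad\widehat\Div=\Div+\theta\,(\Ent-\widehat\Ent)+o(\theta\gamma).
\end{equation}

In case (i), $\Lin$ and $\Div$ are $O(n^{-4})=o(\theta\gamma)$. Moreover $P\varphi=\frac1s\sum_jP(x_j)/r_j\le1$, and $\widehat\Ent=\Ent+o(\gamma)$ by (b). So all three checks pass.

For (ii), suppose that all three checks pass. By (d), $P\varphi\le1+\gamma/4$. The inequality $\ln u\le u-1$ gives
\[
\widehat\Ent-\frac1s\sum_j\ln\frac1{P(x_j)}=\frac1s\sum_j\ln\frac{P(x_j)}{r_j}\le P\varphi-1\le\frac\gamma4 .
\]
By (b), $\widehat\Ent-\Ent\le\gamma/4+o(\gamma)$. Now~\eqref{eq:estimates} shows that $\Lin$ and $\Div$ are both at most $(3/4+o(1))\theta\gamma$.
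\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}
We use one Poisson tail bound. Let $X_x$ be independent Poisson variables with means $\lambda_x$ summing to $\lambda$, and let $\epsilon_x\in\{-1,1\}$ be fixed signs. Since $e^u-1-u\le u^2$ for $|u|\le1$, the exponential moment at $\rho/2$ gives
\begin{equation}\label{eq:poisson}
\Pr\Bigl[\sum_x\epsilon_x(X_x-\lambda_x)>\rho\lambda\Bigr]\le e^{-\rho^2\lambda/4}.
\end{equation}
Every mean that we consider satisfies $\rho^2\lambda_x\ge\rho^2k/(2n)\ge\frac12\ln^2N$.

The distribution $P$ is fixed in Step~1. The map $\pi$ sends any two distinct points to a uniform pair of distinct points, and $I$ is determined by coins independent of $\pi$. So $Q$ is balanced. If Step~5 passes then $|f|\le1$, and Lemma~\ref{lem:tags} applies.

\subsubsection{Completeness}
We first show that Step~3 succeeds, by the second-moment argument of~\cite[Section~4]{DDTZ26}. Fix a block $i$. By~\eqref{eq:poisson}, the typical vectors have total likelihood at least $1-2be^{-(\ln^2N)/8}\ge1/2$. They lie in $\Sigma$ because $2k<|\F|$. If one of them has $N^2W_{q^*,i}(z)\ge1$, it qualifies. Otherwise the expected number of qualifying vectors is at least
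\[
\sum_{z\text{ typical}}\Bigl(N^2W_{q^*,i}(z)-\frac1{|\Sigma|}\Bigr)\ge\frac{N^2}2-1 .
\]
By pairwise independence, the variance is at most the mean. So no vector qualifies with probability $O(N^{-2})$, and a union bound covers all the blocks.

Lemma~\ref{lem:split}(i) now gives $\Phi(w,Z)=1$, so Step~4 returns the true symbols with high probability. They pass Step~5 by construction. Step~6 passes with high probability because $\max P\le1/M\le1/s$.

\subsubsection{Soundness}
Let $D\in\No$. After Step~2, define
\[
\mu_i(z)=\frac{W_{P,i}(z)}{N^2\,U(z)}.
\]
Since $\E[1/U(z)]\le1+\ln|\Sigma|$, we have $\E\sum_i\sum_z\mu_i(z)\le m(1+2\kappa)/N^2=o(1)$. So with high probability $\mu$ is a weighting. Fix such an outcome of Step~2.

\paragraph{Strings of low cost are rejected.}
Call $z$ \emph{inaccurate} for block $i$ if
\[
\sum_{x\in\text{block }i}|z_x-kP(x)|>\rho k\,P(\text{block }i).
\]
Applying~\eqref{eq:poisson} with the signs of $z_x-kP(x)$ gives $W_{P,i}(z)\le e^{-(b\ln^2N)/8}\le e^{-3\kappa}$ for such a $z$. Since $U(z)\ge e^{-2\kappa}$, it has $\cost_i(z)=\kappa$.

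A string $Z$ of cost at most $t$ therefore has at most $t/\kappa$ inaccurate blocks. They contain at most $tb/\kappa\le t/\ln N$ points. On the set $S$ of remaining points, $\sum_{x\in S}|Z_x/k-P(x)|\le\rho$. So $\Phi(w,Z)=0$ by Lemma~\ref{lem:split}(ii).

By Lemmas~\ref{lem:open} and~\ref{lem:tags}, outside an event of probability $o(1)$, acceptance implies that
\begin{equation}\label{eq:three}
\sum_{i\in I}\ln\frac1{\mu_i(z^{(i)})}\ge\frac{\theta t}4,\qquad\Lin\le\theta\gamma,\qquad\Div\le\theta\gamma .
\end{equation}
We show that these three inequalities are incompatible with passing Step~5.

\paragraph{Comparing the two likelihoods.}
For $u\ge1/(2n)$,
\begin{equation}\label{eq:compare}
u-1-\ln u\le7\ln(2n)\,(u\ln u-u+1).
\end{equation}
Indeed, the functions $u-1-\ln u$ and $u\ln u-u+1$ vanish at $1$ along with their first derivatives, and their second derivatives are $1/u^2$ and $1/u$. So for $u\ge1/2$ the first is at most twice the second. For $u<1/2$ the first is at most $\ln(2n)$ and the second exceeds $1/7$.

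For $x\in Q$ put $u_x=P(x)/q_x\ge1/(2n)$. Then
\begin{align*}
\sum_{i\in I}\ln\frac{W_{q,i}(z^{(i)})}{W_{P,i}(z^{(i)})}
&=\sum_{x\in Q}\bigl(k(P(x)-q_x)-z_x\ln u_x\bigr)\\
&=k\,\Lin+\sum_{x\in Q}z_x\,(u_x-1-\ln u_x)\\
&\le k\,\Lin+14k\ln(2n)\,\Div .
\end{align*}
The last line uses $z_x\le2kq_x$ and~\eqref{eq:compare}. Step~5 also ensures $U(z^{(i)})\le N^3W_{q,i}(z^{(i)})$ for each of the $\theta m$ opened blocks. Since $k\gamma=m$, the last two inequalities in~\eqref{eq:three} give
\[
\sum_{i\in I}\ln\frac1{\mu_i(z^{(i)})}\le\theta m\bigl(5\ln N+1+14\ln(2n)\bigr)<\frac{\theta m\ln^2N}4\le\frac{\theta t}4 .
\]
This contradicts the first. So the verifier rejects with high probability.

\subsubsection{Sample, running-time, and communication bounds}
Only Step~6 uses samples, and it uses $\tO(s)=\tO(N^{3/2}/c)$ of them. Steps~1, 2, 4, 5, and~6 communicate $\tO(M)$, $\tO(b)$, $\tO(c)$, $\tO(|Q|)$, and $\tO(s)$ bits. Since $|Q|=m$, each of these is $\tO(c)$. After sorting the splitting and computing prefix sums, the verifier converts a sample in time $\tO(1)$. Each block in Step~5 takes time $\tO(b)$, using fast polynomial multiplication to evaluate $U$. The total time is $\tO(c)$. \qed

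\section{Lower Bound for General Properties}\label{sec:lower}

\begin{theorem}\label{thm:lower}
There are a constant $\sigma>0$ and a property $\Pi$ with the following guarantees. Let $\Yes=\Pi$, and let $\No$ consist of the distributions at total variation distance at least $2\sigma$ from $\Pi$.
\begin{enumerate}[label=(\roman*)]
\item The problem $(\Yes,\No)$ is $\sigma$-decidable in $\NC$.
\item Assume rETH, and let $\alpha\in(1/2,1]$ be rational. No interactive proof for this problem with a $\operatorname{poly}(N)$-time verifier uses $O(N^\alpha)$ samples and $o(N^{3/2-\alpha})$ communication.
\end{enumerate}
\end{theorem}

The notation of this section is independent of Section~\ref{sec:upper}.

\subsection{The property}
It suffices to define $\Pi$ for large $N$ of the form $4J$, and to leave it empty for other $N$. Identify $[N]$ with $[2J]\times\{0,1\}$. For $Y\in\{0,1\}^{2J}$, let
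\[
D_Y(i,a)=\frac1N\Bigl(1+\frac12(-1)^{a+Y_i}\Bigr).
\]
Let $\mathrm{Enc}$ be a Justesen code~\cite{Jus72}, padded to length $J$. It is a binary linear code with a logspace-computable generator matrix, and its dimension and minimum distance are at least $\delta_0J$ for a rational constant $\delta_0\in(0,1)$. Put $\sigma=\delta_0/8$.

Let $\phi$ be a 3-CNF formula on $\ell\le J/2$ variables whose description, including $\ell$, fits in a message of the code. Put $d=\lfloor J/\ell\rfloor\ge2$. Cut the first $\ell d$ coordinates of a string $X\in\{0,1\}^J$ into $\ell$ \emph{segments} of length $d$, and let $\operatorname{par}(X)\in\{0,1\}^\ell$ list their parities. Define
\[
\Pi=\bigl\{D_Y:\ Y=(\mathrm{Enc}(\phi),X)\text{ for some }\phi,X\text{ such that }\operatorname{par}(X)\text{ satisfies }\phi\bigr\}.
\]

\begin{proof}[Proof of Theorem~\ref{thm:lower}(i)]
Given a table $p$, let $Y_i$ be a value of $a$ that maximizes $p(i,a)$. Accept if $D_Y\in\Pi$ and $\|p-D_Y\|_1\le2\sigma$. Recovering $\phi$ from an exact codeword is linear algebra, so this is an $\NC$ computation. Suppose that $p$ is close to a member of $\Pi$ as in Definition~\ref{def:decidable}(i). The two errors in each pair sum to at most $4\sigma/N<1/N$, so that member is recovered and the circuit accepts. Conversely, if the circuit accepts and $\|p-D\|_1\le\sigma$, then $\|D-D_Y\|_1\le3\sigma$, so $D\notin\No$.
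\end{proof}

\subsection{Hiding an assignment in the noise}
Fix $\phi$, and put $\beta=\frac1{2(1-1/d)}\le1$. For $X^0\in\{0,1\}^J$, define a distribution $F_{X^0}$ by the formula for $D_{(\mathrm{Enc}(\phi),X^0)}$, with $\beta$ in place of $\frac12$ at the coordinates that lie in the segments. It can be sampled efficiently from $\phi$ and $X^0$.

Suppose that $\phi$ has a satisfying assignment $a^*$. Choose $X^0$ uniformly. In each segment whose parity disagrees with $a^*$, flip one uniformly random coordinate. Call the result $X$, and let $Y=(\mathrm{Enc}(\phi),X)$. Then $D_Y\in\Pi$.

\begin{lemma}\label{lem:hide}
Let $s=O(N)$. Conditioned on any value of $X$, the law $\mathcal M$ of $s$ samples from $F_{X^0}$ satisfies
\[
1+\chi^2\bigl(\mathcal M\,\|\,D_Y^{\otimes s}\bigr)\le\exp\bigl(O(s^2\ell^2/N^3)\bigr).
\]
\end{lemma}
\begin{proof}
Let $e=X\oplus X^0$. Consider any $X$ with $\operatorname{par}(X)=a^*$ and any $e$ supported on the segments with at most one nonzero entry in each. This pair has probability $2^{-J}d^{-|e|}$. So $e$ is independent of $X$, and its segments are independent. Each segment is zero with probability $1/2$ and is otherwise a uniform unit vector. For coordinates in the segments, put $\bar e_i=e_i-1/(2d)$, which has mean zero.

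Write $F^e=F_{X\oplus e}$. It agrees with $D_Y$ outside the segments. Inside them, indexing by the coordinates of $X$, the choice of $\beta$ gives
\[
F^e(i,a)-D_Y(i,a)=\frac{(-1)^{a+X_i}}N\Bigl(\beta(1-2e_i)-\frac12\Bigr)=-\frac{2\beta\,(-1)^{a+X_i}}N\,\bar e_i .
\]
For an independent copy $e'$, it follows that
\[
\sum_{i,a}\frac{F^e(i,a)F^{e'}(i,a)}{D_Y(i,a)}=1+\frac{32\beta^2}{3N}\langle\bar e,\bar e'\rangle .
\]
We now use the standard second-moment calculation for mixtures~\cite{IS03}. Expanding the square in the definition of $\chi^2$ gives
\[
1+\chi^2=\E_{e,e'}\Bigl(1+\frac{32\beta^2}{3N}\langle\bar e,\bar e'\rangle\Bigr)^s\le\E\exp\bigl(\lambda\langle\bar e,\bar e'\rangle\bigr),\qquad\lambda=\frac{32\beta^2s}{3N}=O(1).
\]
The inner product is a sum of $\ell$ independent terms $\xi$, one per segment. Within a segment,
\[
\xi=\langle e,e'\rangle-\frac{|e|+|e'|}{2d}+\frac1{4d}.
\]
This has mean zero and $|\xi|\le1$. Moreover $|\xi|\le1/d$ unless $\langle e,e'\rangle=1$, which has probability $1/(4d)$. So $\E\xi^2\le1/d$ and $\E\exp(\lambda\xi)\le1+O(\lambda^2/d)$. Multiplying over the segments and using $d=\Theta(N/\ell)$ proves the lemma.
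\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}(ii)}
Suppose that a protocol uses $s=O(N^\alpha)$ samples and $c=o(N^{3/2-\alpha})$ bits. Let $\phi$ have $\ell$ variables and at most $\Delta\ell$ clauses, with $\Delta$ as in Definition~\ref{def:eth}. Let $N$ be the least multiple of four above $(K\ell)^{1/(3/2-\alpha)}$, for a large constant $K$. Then $N=\operatorname{poly}(\ell)$ and $c=o(\ell)$. Since $\alpha>1/2$, we have $\ell\log\ell=o(N)$, so $\phi$ fits in the code. Also $s\ell/N^{3/2}=O(1/K)$. We choose $K$ so that Lemma~\ref{lem:hide} bounds the total variation distance between $\mathcal M$ and $D_Y^{\otimes s}$ by $1/12$.

Let $\operatorname{val}(X^0)$ be the largest acceptance probability over all provers when the samples come from $F_{X^0}$.

\textbf{Unsatisfiable formulas.} If $\phi$ is unsatisfiable, every member of $\Pi$ carries a codeword other than $\mathrm{Enc}(\phi)$. Each differing coordinate contributes $1/N$ to the total variation distance. So $F_{X^0}$ is at distance at least $\delta_0J/N=2\sigma$ from $\Pi$, and $\operatorname{val}(X^0)\le1/3$ for every $X^0$.

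\textbf{Satisfiable formulas.} If $\phi$ is satisfiable, consider the prover who generates $X$ from $X^0$ as above and then plays the honest strategy for $D_Y$. Given $X$, this strategy has no further dependence on $X^0$. By completeness and Lemma~\ref{lem:hide}, it succeeds with probability at least $2/3-1/12=7/12$. Hence $\E\operatorname{val}(X^0)\ge7/12$, and $\operatorname{val}(X^0)\ge1/2$ with probability at least $1/6$.

\textbf{Estimating the value.} We follow Goldreich and H{\aa}stad~\cite{GH98}. A deterministic prover maps partial transcripts to next bits, so there are at most $2^{2^{c+1}}$ such provers. Draw $2^{O(c)}$ independent copies of the verifier's coins and samples. By Hoeffding's inequality and a union bound, with probability at least $0.999$ the empirical acceptance rate of every deterministic prover is within $1/20$ of its acceptance probability. For each complete transcript, count the copies that are consistent with it and accept. Then work up the tree of transcripts, adding at the verifier's moves and maximizing at the prover's moves. This finds the largest empirical rate in time $2^{O(c)}\operatorname{poly}(N)=2^{o(\ell)}$.

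Estimate $\operatorname{val}(X^0)$ in this way for twenty independent choices of $X^0$, and declare $\phi$ satisfiable if some estimate exceeds $0.4$. The error probability is at most $(5/6)^{20}+0.02<1/3$. This contradicts rETH. \qed

\section{Public-Coin and Differentially Private Protocols}\label{sec:public}
We return to the notation of Section~\ref{sec:upper}. We use the following transformation.

\begin{lemma}[{\cite[Section~6]{DDTZ26}}]\label{lem:generic}
A public-coin protocol with error at most $1/6$ can be turned into an $\eps$-DP public-coin protocol with error at most $1/3$, the same communication, and $\lceil6/\eps\rceil$ times as many samples.
\end{lemma}

\begin{theorem}\label{thm:public}
Let $(\Yes,\No)$ be $\sigma$-decidable in $\NC$, and let $N^{3/4}\le c\le N$. The problem has a public-coin interactive proof with $\tO(c)$ communication and $\tO(N^2/c^{3/2})$ samples. For every $\eps\in(0,1]$, it has an $\eps$-DP one with $\tO(c)$ communication and $\tO(N^2/(\eps c^{3/2}))$ samples. In particular, $c=N^{4/5}$ gives $\tO(N^{4/5}/\eps)$ samples.
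\end{theorem}
\begin{proof}
Steps~1--5 are public-coin, and so is the protocol for the case $M>N$. It suffices to replace Lemma~\ref{lem:tags} by a test with the same two guarantees and no messages. We use a $\chi^2$ statistic, as in~\cite{ADK15}. Let
\[
s'=\Bigl\lceil\Bigl(\frac{\sqrt{n/\theta}}\gamma+\frac1{\theta\gamma^2}\Bigr)\ln^4N\Bigr\rceil=\tO\bigl(N^2/c^{3/2}\bigr),
\]
and let $\widehat P_1,\widehat P_2$ be the empirical distributions of two independent batches of $s'$ samples from $P$. Put
\[
\chi=\sum_{x\in Q}\frac{(P(x)-q_x)^2}{q_x},\qquad
\widehat\chi=\sum_{x\in Q}\frac{(\widehat P_1(x)-q_x)(\widehat P_2(x)-q_x)}{q_x}.
\]
The verifier computes $\widehat\Lin$ from $\widehat P_1$, and accepts if $\widehat\Lin$ and $\widehat\chi$ are both at most $\theta\gamma/2$. With high probability $\widehat\Lin=\Lin+o(\theta\gamma)$, as before; that estimate used only $P(Q)\le\theta\ln N$.

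Write $\langle u,v\rangle=\sum_{x\in Q}u(x)v(x)/q_x$ and $\xi_j=\widehat P_j-P$. Then
\[
\widehat\chi-\chi=\langle P-q,\xi_1\rangle+\langle P-q,\xi_2\rangle+\langle\xi_1,\xi_2\rangle,
\]
and the three terms have mean zero and are uncorrelated. For fixed $v$, the variance of $\langle v,\xi_j\rangle$ is at most $\frac1{s'}\sum_{x\in Q}P(x)v(x)^2/q_x^2$. Also $\E\,\xi_j(x)^2\le P(x)/s'$. Hence
\[
\operatorname{Var}\widehat\chi\le2\chi\nu+\nu^2,\qquad\text{where}\qquad\nu^2=\frac1{s'^2}\sum_{x\in Q}\frac{P(x)^2}{q_x^2}.
\]
Since $q_x\ge1/(2n)$ and $\gamma\le1$,
\[
\nu^2\le\frac{2\theta n+4n\chi}{s'^2}\le\frac{2(\theta\gamma+\chi)^2}{\ln^8N}.
\]
So $\widehat\chi=\chi+o(\theta\gamma+\chi)$ with high probability. True tags have $\chi=o(\theta\gamma)$ and are accepted. Conversely, outside an event of probability $o(1)$, acceptance implies $\Lin\le\theta\gamma$ and $\chi\le\theta\gamma$. The inequality $\ln u\le u-1$ gives $\Div\le\chi$, so both guarantees of Lemma~\ref{lem:tags} hold. The private version follows from Lemma~\ref{lem:generic}.
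\end{proof}

\section{A Polynomial-Time Prover}\label{sec:efficient}

\begin{theorem}\label{thm:efficient}
Every problem that is $\sigma$-decidable in $\NC$ has an interactive proof with $\tO(N^{7/8})$ samples, communication, and verifier time, whose honest prover runs in time $\operatorname{poly}(N)$ given the probabilities of $D$.
\end{theorem}
\begin{proof}
Use the parameters of Section~\ref{sec:params} with $c=N^{7/8}$, except that $\gamma=\rho^2/(25b^3)$. Define $s$ and $M$ by~\eqref{eq:s}. Then $s=\tO(\sqrt N\,b^3+b^7)=\tO(N^{7/8})$, and $M=\tO(N^{7/8})\le N$.

We replace steering by rounding with a random offset, as in~\cite{ILPS22}. In Step~2 the verifier sends, in place of $U$, a uniform multiple $u$ of $1/n$ in $[0,1)$. For $q\in[1/(2n),1]$ put $y(q)=u+\rho^{-1}\ln(2nq)$. For a tag $q$, let $\zeta(q)$ be the integer obtained by computing $y(q)$ to within $1/n$, by a fixed procedure, and rounding to the nearest integer. For an integer $z\ge0$, let $v(z)$ be $\min\{1,e^{\rho(z-u)}/(2n)\}$, computed to within $n^{-5}$.

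The honest string is $Z^*_x=\zeta(q^*_x)$. Step~4 uses the predicate $\Phi(w,Z)=\Psi((v(Z_x))_x)$, with $u$ included in $w$. In Step~5 the verifier checks that $z_x=\zeta(q_x)$ on $Q$. Step~6 uses $f=0$. Every message of the honest prover is now computable in polynomial time.

\paragraph{Completeness.}
We have $|v(Z^*_x)-q^*_x|\le0.6\rho q^*_x$ for all $x$. So Lemma~\ref{lem:split}(i) applies, and all steps pass with high probability.

\paragraph{Soundness.}
Let $D\in\No$, and define $Z^*$ from the true tags for the prover's splitting. Let $\omega=1/(2b|\F|)$, so that $\ln N\le\ln(1/\omega)\le3\ln N$. Let $\mu_i(z)=\frac12\omega^j$, where $j$ is the number of points of block $i$ at which $z$ differs from $Z^*$. This is a weighting, since its sum is at most $\frac12(1+\frac1{2b})^b<1$.

As $\kappa\ge b\ln N$, we have $\cost_i(z)\ge j\ln N$. So a string of cost at most $t$ agrees with $Z^*$ outside at most $t/\ln N$ points, and Lemma~\ref{lem:split}(ii) shows that $\Phi$ rejects it. By Lemma~\ref{lem:open}, with high probability the verifier rejects or the number of $x\in Q$ with $z_x\ne Z^*_x$ is at least
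\[
\frac{\theta t/4-\theta m\ln2}{3\ln N}\ge\frac{\theta m\ln N}{13}.
\]

Call $x$ \emph{borderline} if $y(P(x))$ is within $1/b$ of $\mathbb Z+\frac12$. This has probability at most $3/b$ over $u$, which is independent of $Q$. Since $|Q|/b=\theta m$, with high probability at most $\theta m\sqrt{\ln N}$ points of $Q$ are borderline. So at least $\theta m$ points of $Q$ have $z_x\ne Z^*_x$ and are not borderline.

At each such point, $Z^*_x$ is the integer nearest to $y(P(x))$. If Step~5 passes, then $\zeta(q_x)\ne Z^*_x$, so $|y(q_x)-y(P(x))|\ge1/(2b)$. Thus $a=\ln(q_x/P(x))$ has $|a|\ge\rho/(2b)$. The point contributes
\[
P(x)\,(e^a-1-a)\ge\frac1{2n}\cdot\frac13\Bigl(\frac\rho{2b}\Bigr)^2
\]
to $\Div$. Hence $\Div\ge\theta\rho^2/(24b^3)>\theta\gamma$, and by Lemma~\ref{lem:tags} the verifier rejects with high probability.
\end{proof}

\section{Future Work}
\begin{enumerate}
\item What is the exponent when the distance to the property can be approximated in $\NC$? It lies in $[1/2,3/4]$. The property in Section~\ref{sec:lower} is not a candidate, because approximating the distance of $F_{X^0}$ to it would decide satisfiability.
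\item Can a public-coin verifier, or a polynomial-time honest prover, reach $\tO(N^{3/4})$? Theorem~\ref{thm:lower} applies to both settings, and our upper bounds for them have exponents $4/5$ and $7/8$.
\item How many samples are needed when the communication is below $N^{3/4}$? Theorem~\ref{thm:lower} extends down to communication $\sqrt N$, but Theorem~\ref{thm:upper} does not.
\end{enumerate}

\paragraph{AI Disclosure:} This paper, including its proofs, was written by an AI system. The proofs have not been independently checked.

\end{document}
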